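\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\FF}{{\mathbb F}}
\newcommand{\Qb}{\overline{\QQ}}
\newcommand{\Fb}{\overline{\FF}}
\newcommand{\CH}{{\rm CH}}
\newcommand{\Griff}{{\rm Griff}}
\newcommand{\End}{{\rm End}}
\newcommand{\Pic}{{\rm Pic}}
\newcommand{\Alb}{{\rm Alb}}
\newcommand{\half}{\tfrac12}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title[Griffiths Groups of Powers of Irregular Varieties]
{Torsion in the Griffiths Groups of Powers of Irregular Varieties}
\author{Claude}
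\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that homological and algebraic equivalence differ on a power of every
smooth projective complex variety whose Albanese variety is not of CM type.
We also show that O'Grady's modified diagonal of order $2g+1$ is non-zero in the
integral Chow group for every complex abelian variety of dimension $g\geq 1$.
\end{abstract}
\maketitle

\section{Introduction}
Cycles that are homologically but not algebraically trivial were discovered by
Griffiths \cite{Gr}. On abelian varieties they were found by Ceresa \cite{Ce} for
very general Jacobians of dimension at least $3$. Nori \cite{No} and Fakhruddin
\cite{Fa} proved that very general abelian varieties of dimension $3$ and $5$ have
Griffiths groups of infinite rank. These results need the curves that lie on a
Jacobian or a Prym variety. For a very general principally polarized abelian
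variety of dimension at least $6$ we know of no non-zero Griffiths class in the
literature, either on the variety or on one of its powers. Torsion in Griffiths
groups was exhibited on specially constructed varieties by Schoen \cite{S1},
Totaro \cite{To}, Soul\'e and Voisin \cite{SV} and Schreieder \cite{Sch}.

Here we show that such torsion appears on the powers of almost any irregular
variety. If $X$ is smooth and projective and its Albanese variety has dimension $g$
and is not of CM type, then $\Griff^{g+1}(X^{2g+1})$ contains an explicit element of
order $2$ (Theorem \ref{main}). No genericity is assumed, so the result applies
also to varieties defined over $\Qb$. It covers the Albanese varieties of CM type
too, apart from those for which the Hodge decomposition and all its conjugates are
defined over $\ZZ_2$. We call these $2$-split. The exception disappears on a
suitable \'etale double cover of $X$ (Corollary \ref{cover}).

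A companion of our cycle is the modified diagonal $\Gamma^{2g+1}(A)$ of an abelian
variety $A$ of dimension $g$. O'Grady \cite{OG} conjectured that it is a torsion
class and Moonen and Yin \cite{MY} proved this, which leaves the question whether it
is zero. For an elliptic curve it is killed by $6$ according to Gross and Schoen
\cite{GS}. Moonen and Polishchuk showed that it is killed by $2$ and that it is
non-zero for the curve with $j=1728$, see \cite{MP}, 2.5 and 2.6. We prove that
$\Gamma^{2g+1}(A)$ is never zero, and that it is not algebraically trivial if $A$ is
not $2$-split (Theorem \ref{diagonal}). For elliptic curves the latter condition is
also necessary.

We first study a tensor $\xi$ that is attached to every vector space over $\FF_2$.
We then show that both cycles have Abel--Jacobi invariant $\half\xi$, by an
integration for the modified diagonal and by specializing to a product of elliptic
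curves for the other cycle. Following Griffiths, it remains to decide whether this
point lies in the algebraic part of the intermediate Jacobian. That is possible
because $\xi$ determines the Frobenius map. The last section gives a version over
$\Fb_p$. Our classes are torsion and give no information on $\Griff\otimes\QQ$, and
for $2$-split abelian varieties of dimension at least $2$ we do not decide whether
they are algebraically trivial.

Chow groups have integral coefficients. Varieties are connected and, except in
Section \ref{finite}, defined over $\CC$. Throughout we have $g\geq 1$ and $n=2g+1$.

\section{A Tensor Modulo Two}\label{tensor}
For a vector space $W$ of dimension $2g$ over $\FF_2$ we put
$$
\xi(W)=\sum_{v\in W} v^{\otimes n}\in W^{\otimes n}.
$$
If $H$ is a free module of rank $2g$ over $\ZZ$ or $\ZZ_2$ we write $\xi(H)$ for
$\xi(H/2H)$. We view $\xi=\xi(W)$ as a multilinear form on
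$W^*={\rm Hom}(W,\Fb_2)$. On this space we have the Frobenius map $F$, given by
$(F\varphi)(v)=\varphi(v)^2$ for $v\in W$. It is additive and bijective, and
$F(t\varphi)=t^2F\varphi$. We also have the determinant of $2g$ elements of $W^*$,
which does not depend on the choice of a basis of $W$.

\begin{lemma}\label{xi}
Let $v_1,\ldots,v_{2g}$ be a basis of $W$.
\begin{enumerate}
\item We have $\xi=\sum_u v_{u(1)}\otimes\cdots\otimes v_{u(n)}$, where $u$ runs over
the surjections $\{1,\ldots,n\}\to\{1,\ldots,2g\}$. In particular $\xi\neq 0$.
\item For $\varphi,\varphi_3,\ldots,\varphi_n\in W^*$ we have
$$
\xi(\varphi,\varphi,\varphi_3,\ldots,\varphi_n)=\det(F\varphi,\varphi_3,\ldots,\varphi_n).
$$
\end{enumerate}
\end{lemma}
\begin{proof}
For any $m$ the coefficient of $v_{u(1)}\otimes\cdots\otimes v_{u(m)}$ in
$\sum_v v^{\otimes m}$ is the number of vectors whose coordinates with index in the
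image of $u$ are all $1$. This number is odd exactly when $u$ is surjective. Taking
$m=n$ gives (1). Taking $m=2g$ shows that $\sum_v v^{\otimes 2g}$ is the permanent,
which in characteristic $2$ is the determinant. Now (2) follows from
$\varphi(v)^2=(F\varphi)(v)$.
\end{proof}

An idempotent endomorphism $e$ of a free module $M$ defines a grading on
$M^{\otimes n}$. The part of {\em $e$-degree} $j$ is the sum of the tensor products
with $j$ factors ${\rm Im}(e)$ and $n-j$ factors ${\rm Ker}(e)$. For a scalar $s$ the
map $(1+se)^{\otimes n}$ acts on this part by $(1+s)^j$. We denote by $O$ the
valuation ring of $\Qb_2$ and by ${\mathfrak m}$ its maximal ideal.

\begin{proposition}\label{key}
Let $M$ be a free $\ZZ_2$-module of rank $2g$ and let $e$ be an idempotent of rank
$g$ in $\End(M\otimes\Qb_2)$. Suppose that $\xi(M)$ is the reduction modulo $2$ of an
element $x\in M^{\otimes n}$ that has components of $e$-degree $g$ and $g+1$ only.
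Then $e\in\End(M\otimes O)$. If moreover $e$ commutes with its conjugates under
${\rm Gal}(\Qb_2/\QQ_2)$, then $e\in\End(M)$.
\end{proposition}
\begin{proof}
Put $W=M/2M$ and write $x=x_g+x_{g+1}$. For $s\in\Qb_2$ we have
\begin{equation}\label{linear}
(1+se)^{\otimes n}x=(1+s)^g(x+s\,x_{g+1}).
\end{equation}
Suppose that $e$ is not integral. Then there is an $a\in{\mathfrak m}$ such that
$b=ae$ is integral and has non-zero reduction $\bar b$ modulo ${\mathfrak m}$. From
$b^2=ab$ we get $\bar b^2=0$. Equation (\ref{linear}) with $s=a$ shows that
$y=a\,x_{g+1}$ is integral. Taking for $s$ an arbitrary element of $aO$ and reducing,
we find
\begin{equation}\label{affine}
(1+t\bar b)^{\otimes n}\xi=\xi+t\bar y\qquad\hbox{for all } t\in\Fb_2.
\end{equation}
Let $w\in\End(W^*)$ be the transpose of $\bar b$ and put $h=1+tw$. Then $h^2=1$ and
$\det h=1$. By Lemma \ref{xi} the value of the left hand side of (\ref{affine}) on
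$(\varphi,\varphi,\varphi_3,\ldots,\varphi_n)$ is
$$
\det(Fh\varphi,h\varphi_3,\ldots,h\varphi_n)=\det(hFh\varphi,\varphi_3,\ldots,\varphi_n),
$$
and we have
$$
hFh\varphi=F\varphi+t\,wF\varphi+t^2Fw\varphi+t^3wFw\varphi .
$$
By (\ref{affine}) the coefficient of $t^2$ in this determinant vanishes for all
$\varphi_3,\ldots,\varphi_n$. Hence $Fw\varphi=0$ for all $\varphi$, so $w=0$. This
contradiction shows that $e$ is integral.

Let $\bar e$ be the reduction of $e$ and let $W^*=U_0\oplus U_1$ be the decomposition
into eigenspaces for its transpose. Both have dimension $g$. The tensor $\xi$ has
components of $\bar e$-degree $g$ and $g+1$ only, so it vanishes whenever $g+2$ of
its arguments lie in the same space $U_j$. Take $\varphi\in U_j$ and let
$\varphi_3,\ldots,\varphi_{g+2}$ be a basis of $U_j$. Then
$\det(F\varphi,\varphi_3,\ldots,\varphi_n)=0$ for every choice of the last $g-1$
arguments, and therefore $F\varphi\in U_j$. So $U_0$ and $U_1$ are stable under $F$,
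which means that $\bar e$ is defined over $\FF_2$.

Now let $\sigma\in{\rm Gal}(\Qb_2/\QQ_2)$ and $d=e-\sigma(e)$. We have just seen that
$d\equiv 0$ modulo ${\mathfrak m}$, so $1-d^2$ is invertible. If $e$ and $\sigma(e)$
commute then $d^3=d$, hence $d=0$. If this holds for all $\sigma$, the matrix entries
of $e$ lie in $O\cap\QQ_2=\ZZ_2$.
\end{proof}

\section{The Modified Diagonal}\label{moddiag}
Let $Y$ be a smooth projective variety and let $L$ be the lattice
$H^{2c-1}(Y,\ZZ)/{\rm torsion}$. We regard the intermediate Jacobian $J^c(Y)$ as the
real torus $L_\RR/L$, and we write
$$
\Phi:\CH^c(Y)_{\rm hom}\to J^c(Y)
$$
for the Abel--Jacobi map. It commutes with pull back, and
$\Phi(z\cdot z')=\Phi(z)\cup[z']$ for $z$ homologically trivial and $z'$ arbitrary.
We refer to \cite{Vo} for these facts. An element $\eta\in L/2L$ defines a
$2$-torsion point $\half\eta$ of $J^c(Y)$, which is zero only if $\eta=0$.

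Let $A$ be an abelian variety of dimension $g$. For a non-empty subset $I$ of
$\{1,\ldots,m\}$ let $\Delta_I\subset A^m$ be the image of the embedding $A\to A^m$
whose $i$-th component is the identity for $i\in I$ and zero for $i\notin I$. The
modified diagonal is
$$
\Gamma^m(A)=\sum_{I\neq\emptyset}(-1)^{m-|I|}\Delta_I\in\CH_g(A^m).
$$
We take $m=n$ and put $\Lambda=H_1(A,\ZZ)$. By Poincar\'e duality the intermediate
Jacobian for cycles of dimension $g$ on $A^n$ is $H_n(A^n,\RR)/H_n(A^n,\ZZ)$, and
$\Lambda^{\otimes n}$ is a K\"unneth summand of $H_n(A^n,\ZZ)$. Translation invariant
forms represent the cohomology of $A^n$ compatibly with the Hodge decomposition. So
the Abel--Jacobi image of a cycle $\partial B$ is given by integrating the invariant
real $n$-forms over $B$.

\begin{proposition}\label{ajgamma}
The cycle $\Gamma^n(A)$ is homologically trivial and
$\Phi(\Gamma^n(A))=\half\xi(\Lambda)$.
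\end{proposition}
\begin{proof}
Put $T=\RR/\ZZ$. An oriented basis $v_1,\ldots,v_{2g}$ of $\Lambda$ identifies $A$
with $T^{2g}$, and hence $A^n$ with a product of $2g$ copies of $T^n$. We regard
piecewise linear chains as currents.

For $I\subset\{1,\ldots,n\}$ let $\epsilon_I\in\ZZ^n$ be the characteristic vector
and let $c_I$ be the loop $t\mapsto t\epsilon_I$ in $T^n$. Then
$\Delta_I=c_I^{\times 2g}$. We put $s_I=\sum_{i\in I}c_{\{i\}}$. Consider the closed
polygon in $\RR^n$ that goes from $0$ to $\epsilon_I$ by unit steps in the directions
$i\in I$, taken in increasing order, and returns to $0$ along a segment. Let $\tau_I$
be the image in $T^n$ of the cone with vertex $0$ over this polygon. Then
$\partial\tau_I=s_I-c_I$. For $i<j$ we have
\begin{equation}\label{area}
\int_{\tau_I}dx_i\wedge dx_j=
\begin{cases}1/2&\hbox{if } i,j\in I,\\ 0&\hbox{otherwise.}\end{cases}
\end{equation}
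Indeed, in the first case the polygon projects to the boundary of the triangle with
vertices $(0,0)$, $(1,0)$, $(1,1)$, and in the second case one of the two coordinates
is constant. For $I=\emptyset$ all these chains are zero.

The $n$-chain
$$
B_I=\sum_{k=1}^{2g}(-1)^{k}\,s_I^{\times(k-1)}\times\tau_I\times c_I^{\times(2g-k)}
$$
has boundary $c_I^{\times 2g}-s_I^{\times 2g}$. For every proper subset $S$ of
$\{1,\ldots,n\}$ we have
\begin{equation}\label{alternating}
\sum_{I\supset S}(-1)^{n-|I|}=0 .
\end{equation}
A product $c_{\{i_1\}}\times\cdots\times c_{\{i_{2g}\}}$ involves fewer than $n$
indices, so (\ref{alternating}) gives $\sum_I(-1)^{n-|I|}s_I^{\times 2g}=0$. Hence
$\Gamma^n(A)$ is the boundary of $B=\sum_I(-1)^{n-|I|}B_I$.

A basis of $H^n(A^n,\ZZ)$ is given by the forms
$\alpha=\alpha_1\times\cdots\times\alpha_{2g}$, where
$\alpha_k=\bigwedge_{i\in S_k}dx_i$ on the $k$-th copy of $T^n$ and
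$\sum_k|S_k|=n$. The integral of $\alpha$ over $B_I$ vanishes unless all $S_k$ are
non-empty and contained in $I$. In that case one $S_k$ has two elements and the others
have one, and by (\ref{area}) the integral is $\pm1/2$ with a sign independent of $I$.
Using (\ref{alternating}) again we see that $\int_B\alpha=\pm 1/2$ if the $S_k$ are
the fibres of a surjection $u:\{1,\ldots,n\}\to\{1,\ldots,2g\}$, and that
$\int_B\alpha=0$ otherwise. The element of the dual basis that corresponds to such a
form is $\pm v_{u(1)}\otimes\cdots\otimes v_{u(n)}$. We conclude by Lemma \ref{xi}.
\end{proof}

\begin{remark}
For $g=1$ this is a computation of a harmonic volume in the sense of Harris
\cite{Ha}. The values $1/2$ occur in the same way for hyperelliptic curves, where
they were determined by Tadokoro \cite{Ta}.
\end{remark}

\section{The Product of the Poincar\'e Classes}\label{poincare}
The invariant of the modified diagonal lies in a tensor power of $H_1$. In order to
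pull back along an Albanese map we need a cycle whose invariant lies in a tensor power
of $H^1$. Let $\hat A$ be the dual of $A$ and let $P$ be the normalized Poincar\'e
bundle on $\hat A\times A$. Let $\ell_i\in\CH^1(\hat A\times A^n)$ be the pull back of
$c_1(P)$ under the projection to $\hat A$ and the $i$-th factor $A$, and let
$\pi:\hat A\times A^n\to A^n$ be the projection.

\begin{definition}
We put $Z(A)=\pi_*(\ell_1\cdots\ell_n)\in\CH^{g+1}(A^n)$.
\end{definition}

The next lemma is the eigenvalue argument of Beauville \cite{Be}, applied to
multiplication by $-1$.

\begin{lemma}\label{two}
We have $2Z(A)=0$, and $Z(A)$ is homologically trivial.
\end{lemma}
\begin{proof}
The automorphism $(-1)\times{\rm id}$ of $\hat A\times A^n$ preserves the fibres of
$\pi$ and sends each $\ell_i$ to $-\ell_i$. As $n$ is odd we get $Z(A)=-Z(A)$. The
second statement follows because the cohomology of $A^n$ has no torsion.
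\end{proof}

For an elliptic curve $E$ and a subset $S$ of $\{1,\ldots,n\}$ we define in the same
way $Z_S(E)=\pi_*(\prod_{i\in S}\ell_i)\in\CH^{|S|-1}(E^n)$.

\begin{lemma}\label{elliptic}
If $|S|\leq 1$ then $Z_S(E)=0$. If $|S|\geq 2$ then $Z_S(E)$ is the pull back of
$\Gamma^{|S|}(E)$ under the projection $E^n\to E^S$. In particular $Z(E)=\Gamma^3(E)$.
\end{lemma}
\begin{proof}
The first statement holds because $\pi_*(1)=0$ and $\ell_i$ has degree $0$ on the
fibres of $\pi$. For the second we may work on $\hat E\times E^S$. We identify
$\hat E$ with $E$ and use coordinates $y$ and $x_i$. Then $\ell_i=D_i-G_i-R$ with
$$
D_i=\{x_i=y\},\qquad G_i=\{x_i=0\},\qquad R=\{y=0\}.
$$
We have $R^2=0$ and $R\cdot(D_i-G_i)=0$, hence
$\prod_{i\in S}\ell_i=\prod_{i\in S}(D_i-G_i)$. The transversal intersection
$\prod_{i\in I}D_i\prod_{i\in S-I}G_i$ is mapped isomorphically onto $\Delta_I$ if
$I\neq\emptyset$ and is contracted if $I=\emptyset$.
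\end{proof}

We put $H=H^1(A,\ZZ)$ and view $H^{\otimes n}$ as a K\"unneth summand of
$H^n(A^n,\ZZ)$.

\begin{proposition}\label{ajz}
We have $\Phi(Z(A))=\half\xi(H)$ in $J^{g+1}(A^n)$.
\end{proposition}
\begin{proof}
For $g=1$ this follows from Lemma \ref{elliptic}, Proposition \ref{ajgamma} and
Poincar\'e duality on $E$.

Next let $A=E_1\times\cdots\times E_g$. Its Poincar\'e bundle is the exterior product
of those of the factors. Expanding the product $\ell_1\cdots\ell_n$ we get on
$A^n=E_1^n\times\cdots\times E_g^n$ the formula
$$
Z(A)=\sum Z_{S_1}(E_1)\times\cdots\times Z_{S_g}(E_g),
$$
where the sum is over all decompositions
$\{1,\ldots,n\}=S_1\sqcup\cdots\sqcup S_g$. By Lemma \ref{elliptic} a term vanishes
unless one set $S_j$ has three elements and the others have two. Let $a_k,b_k$ be a
basis of $H^1(E_k,\ZZ)$. The Abel--Jacobi image of $Z_{S_j}(E_j)$ is one half of the
sum of the monomials indexed by the surjections $S_j\to\{a_j,b_j\}$. For $k\neq j$ the
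cohomology class of $\Gamma^2(E_k)$ is $\pm(a_k\otimes b_k-b_k\otimes a_k)$. Modulo
$2$ this is the sum of the monomials indexed by the surjections
$S_k\to\{a_k,b_k\}$. Multiplying and adding we find that $\Phi(Z(A))$ is one half of
the sum of the monomials indexed by the surjections
$\{1,\ldots,n\}\to\{a_1,b_1,\ldots,a_g,b_g\}$. By Lemma \ref{xi} this is
$\half\xi(H)$.

Finally let $A$ be arbitrary and choose a polarization. The abelian varieties with a
polarization of the same type are parametrized by the Siegel upper half space, and
the diagonal period matrices give products of elliptic curves. A quotient of this
space by a sufficiently small congruence subgroup is an irreducible quasi-projective
variety with a universal family. Hence there is a projective abelian scheme
${\mathcal A}$ over a smooth connected curve $C$ that has both $A$ and a product of
elliptic curves among its fibres $A_t$.

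The relative Poincar\'e bundle defines a cycle on the $n$-th fibre power of
${\mathcal A}$ whose restriction to $A_t^n$ is $Z(A_t)$. We may discard its vertical
components, since they restrict to zero on every fibre. So $t\mapsto\Phi(Z(A_t))$ is a
normal function, and in particular it is continuous, see \cite{Vo}, II, Chapter 7. By
Lemma \ref{two} it is a section of the finite unramified covering of $C$ formed by the
$2$-torsion points of the intermediate Jacobians. The map
$t\mapsto\half\xi(H^1(A_t,\ZZ))$ is a second continuous section of this covering. The
two agree at one point, hence everywhere.
\end{proof}

\section{The Algebraic Part of the Intermediate Jacobian}\label{hodge}
With $Y$ and $L$ as in Section \ref{moddiag}, let $L'\subset L$ be the intersection
of $L$ with the largest rational Hodge substructure of type $\{(c,c-1),(c-1,c)\}$. By
Griffiths the Abel--Jacobi image of an algebraically trivial cycle lies in the
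subtorus $L'_\RR/L'$ of $J^c(Y)$, see \cite{Vo}, I, Section 12.2. For points of order
two this takes the following form.

\begin{lemma}\label{criterion}
If $z$ is algebraically trivial and $\Phi(z)=\half\eta$, then $\eta$ is the reduction
modulo $2$ of an element of $L'$.
\end{lemma}
\begin{proof}
Let $x\in L$ lift $\eta$. Then $x/2-y\in L'_\RR$ for some $y\in L$, and so $x-2y$
lies in $L'_\RR\cap L=L'$.
\end{proof}

Let again $H=H^1(A,\ZZ)$, and let $e\in\End(H_\CC)$ be the projector onto $H^{1,0}$
along $H^{0,1}$. The part of $e$-degree $j$ of $H_\CC^{\otimes n}$ is the part of
Hodge type $(j,n-j)$. We denote by $N$ the intersection of $H^{\otimes n}$ with the
largest rational Hodge substructure of $H_\QQ^{\otimes n}$ of type
$\{(g+1,g),(g,g+1)\}$.

We recall some facts on the Mumford--Tate group $G$ of $A$, see \cite{De}, Sections 3
and~5. It is the smallest algebraic subgroup of ${\rm GL}(H_\QQ)$ defined over $\QQ$
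such that $G_\CC$ contains the image of the cocharacter $\mu(z)=1+(z-1)e$. It is
connected and reductive, and it preserves every rational Hodge substructure of
$H_\QQ^{\otimes n}$. The abelian variety $A$ is of CM type if and only if $G$ is a
torus. In that case $\mu$ is defined over $\Qb$ and its Galois conjugates are again
cocharacters of $G$. So $e$ lies in $\End(H\otimes\Qb)$ and its conjugates commute
with each other.

\begin{definition}
The abelian variety $A$ is {\em $2$-split} if it is of CM type and
$\iota(e)\in\End(H\otimes\ZZ_2)$ for every embedding $\iota:\Qb\to\Qb_2$.
\end{definition}

The projector for $\hat A$ is the transpose of $1-e$. Hence $A$ is $2$-split if and
only if $\hat A$ is, and the condition may be tested on $H_1(A,\ZZ)$.

\begin{remark}\label{examples}
Suppose that a CM field $K$ of degree $2g$ acts on $A$ up to isogeny. Then $e$ is the
idempotent of $K\otimes\Qb$ given by the CM type, and its field of definition is the
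reflex field. So $A$ can be $2$-split only if $2$ splits completely in the reflex
field. If the maximal order $O_K$ acts on $A$ this condition is also sufficient,
since the idempotents of $K\otimes\QQ_2$ lie in $O_K\otimes\ZZ_2$. An elliptic curve
$E$ is $2$-split if and only if $\End(E)\otimes\ZZ_2\cong\ZZ_2\times\ZZ_2$, that is,
if and only if $\End(E)$ is an imaginary quadratic order of discriminant
$\equiv 1\pmod 8$.
\end{remark}

\begin{proposition}\label{split}
The tensor $\xi(H)$ is the reduction modulo $2$ of an element of $N$ if and only if
$A$ is $2$-split.
\end{proposition}
\begin{proof}
Suppose that $x\in N$ reduces to $\xi(H)$. For $\gamma\in G(\CC)$ we have
$\gamma^{-1}x\in N_\CC$, so $x$ has components of degree $g$ and $g+1$ only with
respect to the idempotent $\gamma e\gamma^{-1}$. Since $x$ is rational, this stays
true after we apply a field isomorphism $\CC\to\Qb_2$ to the idempotent. By
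Proposition \ref{key}, no entry of the matrix of $\gamma e\gamma^{-1}$ in a basis of
$H$ can be equal to $2^{-m}$ with $m\geq 1$. But a non-constant regular function on
the irreducible variety $G_\CC$ omits only finitely many values. Hence
$\gamma e\gamma^{-1}=e$ for all $\gamma$, and $\mu$ factors through the centre of $G$.
The centre is defined over $\QQ$, so it equals $G$ and $A$ is of CM type. Now for
every $\iota:\Qb\to\Qb_2$ the idempotent $\iota(e)$ commutes with its Galois
conjugates, and the second part of Proposition \ref{key} gives
$\iota(e)\in\End(H\otimes\ZZ_2)$.

Conversely, let $A$ be $2$-split and let $e_1,\ldots,e_r$ be the conjugates of $e$.
Let $V$ be the space of tensors in $H^{\otimes n}\otimes\Qb$ that have, for each $j$,
components of $e_j$-degree $g$ and $g+1$ only. It is Galois invariant and hence
defined over $\QQ$. It is stable under $\mu$, because the $e_j$ commute. So $V$ comes
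from a rational Hodge substructure and $V\subset N\otimes\Qb$.

Fix an embedding $\iota$. The $\iota(e_j)$ are commuting idempotents of
$H\otimes\ZZ_2$, so this module has a basis $v_1,\ldots,v_{2g}$ of common
eigenvectors. Each $e_j$ has rank $g$. Therefore, if $u$ is surjective, the monomial
$v_{u(1)}\otimes\cdots\otimes v_{u(n)}$ has $\iota(e_j)$-degree $g$ or $g+1$ for every
$j$. The sum of these monomials thus lies in $N\otimes\Qb_2$, and even in
$N\otimes\ZZ_2$ since $N$ is saturated. By Lemma \ref{xi} it reduces to $\xi(H)$. As
$N$ and $N\otimes\ZZ_2$ have the same image modulo $2$, the proof is complete.
\end{proof}

\section{The Griffiths Groups}\label{griffiths}
We write $\Griff^c(Y)$ for the group of homologically trivial cycles of codimension
$c$ on $Y$ modulo algebraic equivalence. Let $X$ be a smooth projective variety of
irregularity $g$ with a base point $x_0$, and let $f:X\to A=\Alb(X)$ be the Albanese
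map with $f(x_0)=0$. We put
$$
Z(X)=(f\times\cdots\times f)^*Z(A)\in\CH^{g+1}(X^n).
$$

\begin{theorem}\label{main}
Let $X$ be a smooth projective complex variety of irregularity $g\geq 1$. Then $Z(X)$
is homologically trivial and has order $2$ in $\CH^{g+1}(X^{2g+1})$. If $\Alb(X)$ is
not $2$-split, in particular if it is not of CM type, then $Z(X)$ has order $2$ in
$\Griff^{g+1}(X^{2g+1})$.
\end{theorem}
\begin{proof}
By Lemma \ref{two} the class $Z(X)$ is homologically trivial and killed by $2$. The
map $f^*$ identifies $H=H^1(A,\ZZ)$ with $H^1(X,\ZZ)$. By the K\"unneth formula
$H^{\otimes n}$ is then a direct summand of the integral Hodge structure
$L=H^n(X^n,\ZZ)/{\rm torsion}$. Proposition \ref{ajz} gives
$\Phi(Z(X))=\half\xi(H)$, and this is not zero.

Suppose that $Z(X)$ is algebraically trivial. By Lemma \ref{criterion} there is an
element of $L'$ that reduces to $\xi(H)$. Its projection to $H^{\otimes n}$ lies in
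$N$ and also reduces to $\xi(H)$. By Proposition \ref{split} the abelian variety $A$
is $2$-split.
\end{proof}

The theorem applies to every abelian variety that is not of CM type, and so to a very
general one of any dimension and polarization type. It also applies to every curve
whose Jacobian is not of CM type, hyperelliptic or not. On higher powers the torsion
becomes arbitrarily large.

\begin{corollary}\label{rank}
If $\Alb(X)$ is not $2$-split and $m\geq n$, then $\Griff^{g+1}(X^m)$ contains
$(\ZZ/2\ZZ)^{\binom mn}$.
\end{corollary}
\begin{proof}
For each subset $S$ of $\{1,\ldots,m\}$ with $n$ elements let $z_S$ be the pull back
of $Z(X)$ under $X^m\to X^S$. Embed $X^S$ in $X^m$ by setting the other coordinates
equal to $x_0$. Then $z_S$ restricts to $Z(X)$ on $X^S$. For $S'\neq S$ the class
$z_{S'}$ restricts to zero, because $P$ is trivial on $\hat A\times\{0\}$. So the
$z_S$ are linearly independent over $\FF_2$ in the Griffiths group.
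\end{proof}

\begin{corollary}\label{cover}
Every smooth projective complex variety $X$ with $b_1(X)>0$ has a connected \'etale
cover $X'$ of degree at most $2$ such that a Griffiths group of a power of $X'$
contains an element of order $2$.
\end{corollary}
\begin{proof}
We may assume that $A=\Alb(X)$ is $2$-split. Put $\Lambda=H_1(A,\ZZ)$ and fix
$\iota$. The Hodge decomposition gives $\Lambda\otimes\ZZ_2=M_0\oplus M_1$. Choose a
homomorphism $\Lambda\otimes\ZZ_2\to\FF_2$ that is non-zero on both summands, and let
$\Lambda'\subset\Lambda$ be its kernel on $\Lambda$. Then $\Lambda'\otimes\ZZ_2$ is
not stable under the projection to $M_1$. Let $X'$ be the double cover defined by the
inverse image of $\Lambda'$ under the surjection $\pi_1(X)\to\Lambda$. The map
$H_1(\Alb(X'),\ZZ)\to\Lambda$ is a morphism of Hodge structures with image $\Lambda'$.
If $\Alb(X')$ were $2$-split, then $\Lambda'\otimes\ZZ_2$ would be stable under the
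projection. Hence Theorem \ref{main} applies to $X'$.
\end{proof}

For the modified diagonal the same reasoning gives the following result.

\begin{theorem}\label{diagonal}
Let $A$ be a complex abelian variety of dimension $g\geq 1$. Then $\Gamma^{2g+1}(A)$
has finite even order in $\CH_g(A^{2g+1})$, and in particular it is not zero. If $A$
is not $2$-split, then its class in the Griffiths group also has finite even order.
\end{theorem}
\begin{proof}
The class is torsion by the theorem of Moonen and Yin \cite{MY}. By Proposition
\ref{ajgamma} all its odd multiples have Abel--Jacobi image $\half\xi(\Lambda)\neq0$.
Suppose that one of them is algebraically trivial. Up to a Tate twist $\Lambda$ is the
Hodge structure $H^1(\hat A,\ZZ)$. Lemma \ref{criterion} and the K\"unneth projection
to $\Lambda^{\otimes n}$ show that $\xi(\Lambda)$ lifts to the lattice $N$ associated
to $\hat A$. By Proposition \ref{split} the abelian variety $\hat A$ is $2$-split,
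hence so is $A$.
\end{proof}

\section{The Cube of an Elliptic Curve}\label{cube}
For a smooth projective variety $Y$ over an algebraically closed field and a prime
$l$ different from the characteristic, Bloch \cite{Bl} defined a map
$$
\lambda:\CH^c(Y)[l^\infty]\to H^{2c-1}(Y,\QQ_l/\ZZ_l(c)).
$$
It is compatible with correspondences and with specialization in smooth projective
families, and over $\CC$ it agrees with the Abel--Jacobi map on homologically trivial
torsion classes, see \cite{Bl}, Section 3. For $c=2$ it is injective, as a consequence
of the theorem of Merkurjev and Suslin, see \cite{MS}, Section 18, and \cite{CSS}. So
a homologically trivial torsion class in $\CH^2$ with trivial Abel--Jacobi image is
zero. This allows us to settle the case $g=1$ completely.

\begin{proposition}\label{classification}
For every complex elliptic curve $E$ the Gross--Schoen cycle $\Gamma^3(E)$ has order
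$2$ in $\CH^2(E^3)$. It is algebraically trivial if and only if $\End(E)$ is an
imaginary quadratic order of discriminant $\equiv 1\pmod 8$.
\end{proposition}
\begin{proof}
We have $\Gamma^3(E)=Z(E)$. By Theorem \ref{main} and Remark \ref{examples} we need
only show that this class is algebraically trivial if $E$ is $2$-split. In that case
$\Phi(Z(E))$ lies in $N_\RR/N$ by Propositions \ref{ajz} and \ref{split}.

Let $a$ span $H^{1,0}(E)$. The space $N_\CC$ is contained in the span of the six
monomials of length three that involve both $a$ and $\bar a$. Since $E$ has complex
multiplication, $a\otimes\bar a$ and $\bar a\otimes a$ are complex linear combinations
of divisor classes on $E^2$. Let $D_1,\ldots,D_r$ be divisors that generate the
N\'eron--Severi group of $E^3$. It follows that the image of the homomorphism of tori
$$
\Pic^0(E^3)^r\to J^2(E^3),\qquad
(\alpha_1,\ldots,\alpha_r)\mapsto\Phi\Bigl(\sum_i D_i\cdot\alpha_i\Bigr)
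$$
contains $N_\RR/N$. A torsion point in the image of a homomorphism of compact tori is
the image of a torsion point. Hence there is an algebraically trivial torsion class
$z\in\CH^2(E^3)$ with $\Phi(z)=\Phi(Z(E))$. By the injectivity recalled above we have
$Z(E)=z$.
\end{proof}

\begin{remark}
Moonen and Polishchuk show that an integral motivic Fourier transform for $E$, in
their sense, can exist only if $\Gamma^3(E)=0$, see \cite{MP}, Theorem 3.11 and its
proof. So the factor $2$ in their theorem is needed for every complex elliptic curve.
\end{remark}

\section{Varieties over the Algebraic Closure of a Finite Field}\label{finite}
Let $p$ be an odd prime. Schoen \cite{S2} found non-zero Griffiths groups over $\Fb_p$
on the cube of the Fermat cubic curve, and Gordon and Joshi \cite{GJ} treated ordinary
abelian threefolds assuming the Tate conjecture for surfaces. Proposition \ref{key}
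gives unconditional examples, with the slope decomposition in the role of the Hodge
decomposition.

Let $A$ be an ordinary abelian variety of dimension $g$ over $\Fb_p$ and put
$M=H^1(A,\ZZ_2)$. Choose a model over a finite field $\FF_q$. Its Frobenius $\phi$
acts semisimply on $M\otimes\Qb_2$. Let $v$ be a $p$-adic valuation on the algebraic
closure of $\QQ$ in $\Qb_2$, normalized by $v(q)=1$. Then $g$ eigenvalues of $\phi$
have valuation $0$ and $g$ have valuation $1$. Let $e_v$ be the spectral projector for
the latter. It does not change if we enlarge $\FF_q$. We call $A$ {\em $2$-split} if
$e_v\in\End(M)$ for all $v$. For an ordinary elliptic curve this again means that the
endomorphism ring has discriminant $\equiv1\pmod 8$.

The definition of $Z(X)$ and Lemma \ref{two} are valid over $\Fb_p$. Here
homologically trivial means that the class in cohomology with $\ZZ_l$-coefficients
vanishes for all $l\neq p$.

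\begin{theorem}\label{charp}
Let $X$ be a smooth projective variety over $\Fb_p$, with $p$ odd. Suppose that its
Albanese variety $A$ has dimension $g\geq 1$ and is ordinary and not $2$-split. Then
$Z(X)$ has order $2$ in $\Griff^{g+1}(X^{2g+1})$.
\end{theorem}
\begin{proof}
We use Bloch's map for $l=2$ and fix a generator of $\ZZ_2(1)$. The canonical lift of
$A$ is a projective abelian scheme over the Witt ring $W(\Fb_p)$, see \cite{Me},
Chapter V. We identify an algebraic closure of the fraction field with $\CC$. The
class $Z(A)$ is the specialization of the corresponding class on the generic fibre.
By Proposition \ref{ajz} and the compatibilities of $\lambda$, the element
$\lambda(Z(X))$ is therefore the image in $H^n(X^n,\QQ_2/\ZZ_2)$ of $x'/2$, where
$x'\in M^{\otimes n}$ is any lift of $\xi(M)$. Here we use that $M=H^1(X,\ZZ_2)$.

Suppose that $Z(X)$ is algebraically trivial. Then $Z(X)=\sum_i T_{i*}(\alpha_i)$,
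with $\alpha_i\in\Pic^0(C_i)(\Fb_p)$ for smooth projective curves $C_i$ and with
$T_i\in\CH^{g+1}(C_i\times X^n)$. The $\alpha_i$ are torsion points, and since
$2Z(X)=0$ we may replace them by their $2$-primary parts. Each $\lambda(\alpha_i)$
lifts to $H^1(C_i,\QQ_2)$. So $\lambda(Z(X))$ is the image of an element $y$ of
$$
V=\sum_iT_{i*}H^1(C_i,\QQ_2)\subset H^n(X^n,\QQ_2).
$$
Then $y-x'/2$ lies in the image of $H^n(X^n,\ZZ_2)$. Hence the K\"unneth component $x$
of $2y$ in $M^{\otimes n}\otimes\QQ_2$ lies in $M^{\otimes n}$ and reduces to $\xi(M)$.

Choose $\FF_q$ so large that $X$, $f$, the $C_i$ and the $T_i$ are defined over it.
The eigenvalues of Frobenius on $V$ have the form $q^g\beta$ with $\beta$ and
$q/\beta$ algebraic integers, so their valuations lie in $[g,g+1]$. On the part of
$M^{\otimes n}\otimes\Qb_2$ of $e_v$-degree $j$ the eigenvalues have valuation $j$.
The K\"unneth projection commutes with Frobenius, so $x$ has components of
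$e_v$-degree $g$ and $g+1$ only. The idempotent $e_v$ and its Galois conjugates are
polynomials in $\phi$ and hence commute. Proposition \ref{key} now gives
$e_v\in\End(M)$ for all $v$, contrary to the assumption.
\end{proof}

\begin{thebibliography}{CSS}
\bibitem[Be]{Be} A.\ Beauville: Sur l'anneau de Chow d'une vari\'et\'e ab\'elienne.
Math.\ Ann.\ {\bf 273} (1986), 647--651.

\bibitem[Bl]{Bl} S.\ Bloch: Torsion algebraic cycles and a theorem of Roitman.
Compositio Math.\ {\bf 39} (1979), 107--127.

\bibitem[Ce]{Ce} G.\ Ceresa: $C$ is not algebraically equivalent to $C^-$ in its
Jacobian. Ann.\ of Math.\ {\bf 117} (1983), 285--291.

\bibitem[CSS]{CSS} J.-L.\ Colliot-Th\'el\`ene, J.-J.\ Sansuc, C.\ Soul\'e: Torsion dans
le groupe de Chow de codimension deux. Duke Math.\ J.\ {\bf 50} (1983), 763--801.

\bibitem[De]{De} P.\ Deligne: Hodge cycles on abelian varieties. In: Lecture Notes in
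Math.\ {\bf 900}, Springer, 1982, 9--100.

\bibitem[Fa]{Fa} N.\ Fakhruddin: Algebraic cycles on generic abelian varieties.
Compositio Math.\ {\bf 100} (1996), 101--119.

\bibitem[GJ]{GJ} B.\ Gordon, K.\ Joshi: Griffiths groups of supersingular abelian
varieties. Canad.\ Math.\ Bull.\ {\bf 45} (2002), 213--219.

\bibitem[Gr]{Gr} P.\ Griffiths: On the periods of certain rational integrals I, II.
Ann.\ of Math.\ {\bf 90} (1969), 460--541.

\bibitem[GS]{GS} B.\ Gross, C.\ Schoen: The modified diagonal cycle on the triple
product of a pointed curve. Ann.\ Inst.\ Fourier {\bf 45} (1995), 649--679.

\bibitem[Ha]{Ha} B.\ Harris: Harmonic volumes. Acta Math.\ {\bf 150} (1983), 91--123.

\bibitem[MS]{MS} A.\ Merkurjev, A.\ Suslin: $K$-cohomology of Severi--Brauer varieties
and the norm residue homomorphism. Izv.\ Akad.\ Nauk SSSR Ser.\ Mat.\ {\bf 46} (1982),
1011--1046.

\bibitem[Me]{Me} W.\ Messing: The crystals associated to Barsotti--Tate groups.
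Lecture Notes in Math.\ {\bf 264}, Springer, 1972.

\bibitem[MP]{MP} B.\ Moonen, A.\ Polishchuk: Divided powers in Chow rings and integral
Fourier transforms. Adv.\ Math.\ {\bf 224} (2010), 2216--2236; arXiv:0904.3995.

\bibitem[MY]{MY} B.\ Moonen, Q.\ Yin: On a question of O'Grady about modified
diagonals. arXiv:1311.1185.

\bibitem[No]{No} M.\ Nori: Cycles on the generic abelian threefold. Proc.\ Indian
Acad.\ Sci.\ Math.\ Sci.\ {\bf 99} (1989), 191--196.

\bibitem[OG]{OG} K.\ O'Grady: Computations with modified diagonals. arXiv:1311.0757.

\bibitem[S1]{S1} C.\ Schoen: Some examples of torsion in the Griffiths group. Math.\
Ann.\ {\bf 293} (1992), 651--679.

\bibitem[S2]{S2} C.\ Schoen: On the computation of the cycle class map for
nullhomologous cycles over the algebraic closure of a finite field. Ann.\ Sci.\
\'Ecole Norm.\ Sup.\ {\bf 28} (1995), 1--50.

\bibitem[Sch]{Sch} S.\ Schreieder: Infinite torsion in Griffiths groups.
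arXiv:2011.15047.

\bibitem[SV]{SV} C.\ Soul\'e, C.\ Voisin: Torsion cohomology classes and algebraic
cycles on complex projective manifolds. Adv.\ Math.\ {\bf 198} (2005), 107--127.

\bibitem[Ta]{Ta} Y.\ Tadokoro: The harmonic volumes of hyperelliptic curves. Publ.\
Res.\ Inst.\ Math.\ Sci.\ {\bf 41} (2005), 799--820.

\bibitem[To]{To} B.\ Totaro: Torsion algebraic cycles and complex cobordism. J.\ Amer.\
Math.\ Soc.\ {\bf 10} (1997), 467--493.

\bibitem[Vo]{Vo} C.\ Voisin: Hodge theory and complex algebraic geometry I, II.
Cambridge University Press, 2002, 2003.
\end{thebibliography}
\end{document}
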